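\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\newcommand{\TO}{\mathrm{TO}}
\newcommand{\STO}{\mathrm{STO}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Gh}{\widehat G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
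\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\sR}{\mathscr R}
\newcommand{\sP}{\mathscr P}
\newcommand{\bF}{\mathbf F}
\newcommand{\bW}{\mathbf W}
\newcommand{\bA}{\mathbb A}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sr}{\mathrm{sr}}

\title{Scholze's test functions for split reductive groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a local field of characteristic $p>0$. Following Scholze, Li-Huerta characterized the local Langlands correspondence for $\GL_n$ over $F$ by a trace identity for test functions built from one-dimensional local shtukas. We prove this identity for every split reductive group, every cocharacter, every level and every $p$, with the Genestier--Lafforgue parameter on the Galois side. For split groups, this is the stable Scholze--Shin conjecture in equal characteristic. We deduce it from a finer result, which expresses each strongly regular twisted orbital integral of the test function in terms of the Bernstein center.
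\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $F=k((\varpi))$ with $k$ a finite field of characteristic $p$. Write $\cO$ for its ring of integers, $F_r$ for its unramified extension of degree $r$, and $v:W_F\to\mathbb Z$ for the map sending geometric Frobenius elements to $1$. Let $\tau\in W_F$ satisfy $r=v(\tau)>0$, and let $h\in C^\infty(\GL_n(\cO))$. Adapting the work of Scholze \cite{Sch13} over $p$-adic fields, Li-Huerta \cite{LH21} defines a function $\phi_{\tau,h}$ on $\GL_n(F_r)$ from the cohomology of deformation spaces of one-dimensional local shtukas. His Theorem A says that a transfer $f_{\tau,h}$ of $\phi_{\tau,h}$ to $\GL_n(F)$ satisfies, up to a Tate twist,
\[
\tr(f_{\tau,h}|\pi)=\tr(\tau|\rec(\pi))\,\tr(h|\pi)\tag{$\diamond$}
\]
for all irreducible smooth $\pi$, where $\rec(\pi)$ turns out to be the semisimple Langlands parameter.

Both sides of $(\diamond)$ make sense for any split connected reductive group $G$ and any irreducible representation $V$ of the dual group $\Gh$. On the left, nearby cycles for local $G$-shtukas bounded by the highest weight of $V$ give a function $\phi^V_{\tau,h}\in C_c^\infty(G(F_r))$; see \ref{ss:test}. On the right, Genestier--Lafforgue \cite{GL17} attach to $\pi$ a semisimple parameter $\rec(\pi):W_F\to\Gh(\Ql)$. There is an element $z^V_\tau$ of the Bernstein center of $G(F)$ that acts on $\pi$ by $\tr(\tau|V\circ\rec(\pi))$. Our first theorem extends $(\diamond)$ to all these data.

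\begin{thmA}
Let $G$ be a split connected reductive group and $V$ an irreducible representation of $\Gh$. Let $\tau\in W_F$ satisfy $v(\tau)>0$, and let $h\in C^\infty(G(\cO))$. Then $f^V_{\tau,h}=z^V_\tau*h$ is a transfer of $\phi^V_{\tau,h}$. In particular, $\phi^V_{\tau,h}$ has a transfer satisfying
\[
\tr(f^V_{\tau,h}|\pi)=\tr(\tau|V\circ\rec(\pi))\,\tr(h|\pi)
\]
for all irreducible smooth representations $\pi$ of $G(F)$.
\end{thmA}

There is no condition on $p$, on the level of $h$, or on the highest weight of $V$. The case treated in \cite{LH21} is the standard representation of $\GL_n$. Unlike \cite{LH21}, we take the map $\rec$ as given.

Transfer only records stable orbital integrals. For groups with endoscopy, one wants the individual twisted orbital integrals, since these are what occur in the Langlands--Kottwitz method. Write $z^V_{\tau,r}$ for the analogue of $z^V_\tau$ for the group $G(F_r)$. For a class function $h$, write $\tilde h$ for its composite with the Shintani norm, which is a function on $G(\cO_r)$; see \ref{ss:lang}.

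\begin{thmB}
In the situation of Theorem A, let $h$ be a class function. For every $\delta\in G(F_r)$ with strongly regular semisimple norm,
\[
\TO_\delta(\phi^V_{\tau,h})=\TO_\delta(z^V_{\tau,r}*\tilde h).
\]
\end{thmB}

Let $\sigma$ be the Frobenius of $F_r/F$. By the Weyl integration formula, Theorem B gives
\[
\tr((\phi^V_{\tau,h},\sigma)|\Pi)=\tr(\tau|V\circ\rec(\Pi))\,\tr((\tilde h,\sigma)|\Pi)
\]
for each $\sigma$-stable irreducible representation $\Pi$ of $G(F_r)$ whose twisted character is locally integrable. Likewise, the identity in Theorem A holds for every choice of transfer if the character of $\pi$ is locally integrable. See \cite{Tsa26} for recent results on local integrability in characteristic $p$; the two theorems do not depend on it. We do not treat non-split groups.

Over $p$-adic fields, Scholze--Shin \cite{SS13} conjectured the generalization of $(\diamond)$, together with endoscopic versions, and proved it for data of EL type. Haines \cite{Hai14} formulated a related conjecture with Kottwitz. In characteristic $p$, the closest results that we know of besides \cite{LH21} concern small level. Haines--Richarz \cite{HR21} compute the test function at parahoric level. The base change fundamental lemma for central elements is studied by Ng\^o \cite{Ngo06}, Feng \cite{Fen20} and Bartling--Ito \cite{BI26} at parahoric level, and by Jiang \cite{Jia26} at depth zero.

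We now describe the proof of Theorem B. Let $\bF$ be a global function field, and let $\bF_r$ be its constant extension of degree $r$. Counting shtukas over $\mathbb F_{q^r}$ produces the twisted trace formula for $G$ over $\bF_r$. Hence the trace of a Frobenius element of degree $r$ on the cohomology of shtukas is the twisted trace of a Hecke operator. We need the same statement for $\tau$, with an excursion operator in place of the Hecke operator. The Chebotarev theorem does not give it, because only finitely many Frobenius classes have degree $r$.

To get around this, we view a place of $\bF_r$ of degree $d$ as $d$ legs that are permuted cyclically. Using a construction of Drinfeld \cite{LZ18}, we show that the resulting traces, for all $d$ at once, are the values of one linear form on an algebra $\sR$ of functions of a global parameter. We then show that Frobenius traces generate $\sR$ as an algebra, with no completion. A theorem of Eteve--Xue \cite{EX24} brings in nearby cycles, and a cuspidal condition at an auxiliary place makes all the cohomology finite-dimensional. To separate the classes in a stable class, we globalize one endoscopic character at a time, and we put the same test function at several places.

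Comparisons of traces through cyclic permutations of legs go back to Ng\^o \cite{Ngo06}, and the exchange of two traces is in the spirit of \cite{BN13}. A generation statement close to ours is proved for $\GL_n$ by Gaitsgory--Lin--Reeves \cite{GLR26}.

\subsection*{Outline}
In \S\ref{s:test} we define the test functions and reduce to groups with simply connected derived group. In \S\ref{s:cusp} we construct the auxiliary cuspidal functions. In \S\ref{s:sht} we count points on stacks of shtukas, and in \S\ref{s:exc} we pass from Frobenius elements to $\tau$. Theorem B is proved in \S\ref{s:B}. In \S\ref{s:A} we deduce Theorem A by a comparison of simple trace formulas of the usual kind.

\subsection*{Notation}
Put $q=\#k$, let $k_r$ be the extension of $k$ of degree $r$, and let $\sigma$ be the $q$-Frobenius acting on scalars. Fix $\ell\ne p$, an isomorphism $\Ql\cong\mathbb C$, and hence $q^{1/2}\in\Ql$. We regard $G$ as a group over $k$, with split maximal torus $T$, Borel subgroup $B$, Weyl group $W$, and lattices $X^*$ and $X_*$. For $V$ irreducible, $[V]\in\pi_1(G)$ is the class of its highest weight. The \emph{degree} of a point of $G$ over a local field is its image in $\pi_1(G)$ under the Kottwitz map. A function has degree $\nu$ if it is supported on elements of degree $\nu$. Haar measures give volume $1$ to the integral points of $G$, and to the maximal compact subgroups of tori.

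\section{Test functions}\label{s:test}
In this section we fix our conventions on stable conjugacy, define $\phi^V_{\tau,h}$, and recall the properties of $\rec$ that we use.

\subsection{}\label{ss:stable}
Let $T^\sr\subset T$ be the open set of regular elements with trivial stabilizer in $W$, and put $\fc=T^\sr/W$. For a field $L\supset k$, a point $a\in\fc(L)$ defines a $W$-torsor, and hence a twist $T_a$ of $T$ over $L$.

Put $R=\Res_{k_r/k}G$. It acts on itself by $\sigma$-conjugation. The class of $N\delta=\delta\sigma(\delta)\cdots\sigma^{r-1}(\delta)$ defines a $k$-morphism $R\to T/W$, which we call the \emph{invariant}. Let $R^\sr$ be the preimage of $\fc$. Over $k_r$ we have $R=G^r$, and the invariant is the class of the product. So $R^\sr\to\fc$ is smooth, and its fiber $R_a$ is a homogeneous space under $R$ with stabilizer $T_a$. Given $\delta\in R_a(L)$, we write $\delta_c$ for the $R(L)$-orbit in $R_a(L)$ attached to $c\in\ker(H^1(L,T_a)\to H^1(L,R))$.

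For $L$ local and $\phi\in C_c^\infty(R(L))$, put
\[
\TO_\delta(\phi)=\int_{T_a(L)\backslash R(L)}\phi(x^{-1}\delta\sigma(x))\,dx,
\qquad
\STO_a(\phi)=\sum_{\delta\in R_a(L)/R(L)}\TO_\delta(\phi).
\]
These are locally constant in $\delta$ and in $a$. For $r=1$ we write $\mathrm O_\gamma$ and $\SO_a$. A function $f\in C_c^\infty(G(L))$ is a \emph{transfer} of $\phi$ if $\SO_a(f)=\STO_a(\phi)$ for all $a\in\fc(L)$.

\subsection{}\label{ss:lang}
Let $L\supset k$ be a local field with integers $\cO_L$, and let $G_{(m)}$ be the Weil restriction of $G$ from $\cO_L/\varpi_L^m$ to $k$. By Lang's theorem, each $\delta\in R(\cO_L)$ can be written as $u\sigma(u)^{-1}$ with $u\in G(\cO_L\widehat\otimes_k\bar k)$. The \emph{Shintani norm} $\mathcal N\delta=u^{-1}(N\delta)u$ lies in $G(\cO_L)$ and is well defined up to conjugacy. For a class function $h$ on $G(\cO_L)$, put $\tilde h=h\circ\mathcal N$. We extend both functions by zero.

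A representation $\lambda$ of $G_{(m)}(k)$ and the Lang covering $u\mapsto u\sigma(u)^{-1}$ define a local system $\cL_\lambda$ on $G_{(m)}$. We normalize it so that its trace function on $k_r$-points is $\tilde h$, where $h$ is the character of $\lambda$. The next lemma is proved by the argument of Kottwitz \cite{Kot86}.

\begin{lem*}
The function $h$ is a transfer of $\tilde h$.
\end{lem*}
\begin{proof}
Put $\gamma=\mathcal N\delta$. Conjugation by $u$ carries the commuting pair $(\delta\sigma,\sigma^r)$ to $(\sigma,\gamma^{-1}\sigma^r)$. Lang's theorem for $\sigma^r$ reverses this step. So $\mathcal N$ is a bijection from $\sigma$-conjugacy classes in $R(\cO_L)$ to conjugacy classes in $G(\cO_L)$. It preserves invariants, and over $a\in\fc(L)$ it preserves stabilizers as subgroups of $T_a(L)$. Both $\SO_a(h)$ and $\STO_a(\tilde h)$ are the sum of $h(\gamma)/\vol(\mathrm{stabilizer})$ over the classes with invariant $a$.
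\end{proof}

\subsection{}\label{ss:test}
Let $\Gr_V$ be the Schubert variety attached to $V$, and let $\cS_V$ be its intersection complex, perverse and pure of weight $0$. The sign $\varepsilon_V=(-1)^{\dim\Gr_V}$ is the value at $[V]$ of a character of $\pi_1(G)$.

For an $\cO$-algebra $A$, write $\zeta$ for the image of $\varpi$. Consider triples $(E,\beta,\iota)$, where $E$ is a $G$-bundle over $A[t]$, $\beta$ is an isomorphism from $E$ to the trivial bundle away from $t=\zeta$, and $\iota$ is an isomorphism from the trivial bundle to $E$ over $t^m=0$. Those with $(E,\beta)\in\Gr_V$ form an $\cO$-scheme $\cY_{m,V}$, which is a $G_{(m)}$-torsor over $\Gr_{V,\cO}$. This is a local model for the restricted shtukas of \cite{GL17}.

The composite $\beta\iota$ identifies the generic fiber of $\cY_{m,V}$ with $(\Gr_V\times G_{(m)})_F$. It identifies the special fiber with a bounded part of the loop group modulo the $m$-th congruence subgroup. Setting $t=\varpi$, each $\delta\in G(F_r)$ whose coset lies in $\Gr_V$ gives a $k_r$-point of the special fiber.

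\begin{defn*}
If $h$ is the character of a representation $\lambda$ of $G(\cO/\varpi^m)$, put
\[
\phi^V_{\tau,h}(\delta)=\varepsilon_V\tr\big(\tau\,\big|\,R\Psi(\cS_V\boxtimes\cL_\lambda)_\delta\big)
\]
for these $\delta$, and extend by zero. Extend linearly to class functions $h$. For general $h$, first average $h$ under conjugation by $G(\cO)$.
\end{defn*}

This function lies in $C_c^\infty(G(F_r))$ and has degree $[V]$. It is independent of $m$ by smooth base change, and independent of $\varpi$ by Beauville--Laszlo gluing. It is locally constant in $\tau$ by Grothendieck's monodromy theorem. Averaging $h$ does not change the orbital integrals of $z^V_\tau*h$, so from now on $h$ is a class function.

Let $V$ be the standard representation of $\GL_n$. After extending $\iota$ to the formal disk, the matrix $\beta\iota$ is the Frobenius of a one-dimensional local shtuka. This gives a formally smooth map from the completion of $\cY_{m,V}$ at $\delta$ to the deformation space of \cite[\S1]{LH21}. On generic fibers, the Lang covering is the covering by level-$m$ structures. By Berkovich's comparison theorem \cite{Ber96}, $\phi^V_{\tau,h}$ is therefore $q^{-r(n-1)/2}$ times the function of \cite{LH21}, for matching conventions on the action of $\GL_n(\cO)$.

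\subsection{}\label{ss:rec}
We normalize parameters so that the Satake function $\phi^V_{\tau,1}$ acts on an unramified representation $\Pi$ of $G(F_r)$ by $\tr(\tau|V\circ\rec(\Pi))$. We use the following facts, for which see \cite[Th\'eor\`eme 0.1 and \S1]{GL17}, \cite{Laf18} and \cite{LH23}.
\begin{enumerate}
\item[(i)] The function $\pi\mapsto\tr(\tau|V\circ\rec(\pi))$ comes from an element of the Bernstein center.
\item[(ii)] The map $\rec$ is compatible with homomorphisms of groups having normal image, and with twists by characters of $(G/G_{\mathrm{der}})(F)$.
\item[(iii)] Over a global function field, the space of cusp forms invariant under a cocompact central lattice is a direct sum of representations $\mathcal A_\rho$, indexed by semisimple global parameters $\rho$. At every place, the constituents of $\mathcal A_\rho$ have as local parameter the semisimplified restriction of $\rho$. The parameter $\rho$ is unramified outside the level.
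\end{enumerate}
If $G_{\mathrm{der}}$ is simply connected, then twisting by unramified characters shows that $z^V_{\tau,r}*\tilde h$ has degree $[V]$ and that $z^V_\tau*h$ has degree $r[V]$.

\subsection{}\label{ss:sc}
We can reduce to this case.
\begin{lem*}
It suffices to prove Theorems A and B when $G_{\mathrm{der}}$ is simply connected.
\end{lem*}
\begin{proof}
Choose a central extension $G_1\to G$ by a split torus $Z$, with $G_{1,\mathrm{der}}$ simply connected. Lift the highest weight of $V$ to get $V_1$, and inflate $h$. We claim that each of the three functions in the theorems, formed for $G_1$, is the pullback of the function for $G$, restricted to degree $[V_1]$ or $r[V_1]$ as appropriate. We also claim that the function for $G$ has degree $[V]$ or $r[V]$.

For $\phi^V_{\tau,h}$, this holds because $\cY_{m,V_1}\to\cY_{m,V}$ is a $Z_{(m)}$-torsor followed by a universal homeomorphism. Each of the other two functions for $G_1$ has a single degree and is invariant under the integral points of $Z$. By \ref{ss:rec}(ii), its integral along $Z$ acts on all irreducible representations as the function for $G$ does, and so equals it.

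Lift $\delta$ of degree $[V]$ to $\delta_1$ of degree $[V_1]$. Since $Z(F)\backslash Z(F_r)$ is compact of volume $1$, the orbital integrals at $\delta$ and $\delta_1$ agree, up to a ratio of measures that depends only on $T_a$. This reduces Theorem B to $G_1$.

For Theorem A, both stable integrals at $a$ vanish unless $a$ lifts to an invariant $a_1$ of degree $r[V_1]$. In that case, the classes with invariant $a_1$ map bijectively to the classes with invariant $a$ of the relevant degree. Surjectivity holds because the norm $Z(\cO_r)\to Z(\cO)$ is onto. Injectivity holds by Hilbert's Theorem 90, because $Z$ acts freely on the lifts of $a$.
\end{proof}

From now on $G_{\mathrm{der}}$ is simply connected, so $\pi_1(G)$ is torsion-free. The set $H^1(L,R)$ is trivial for local and global fields $L$, by Bruhat--Tits and Harder \cite{Har75}. By Steinberg \cite{Ste65}, $T/W$ is the product of an affine space and the split torus $G/G_{\mathrm{der}}$, and $G\to T/W$ has a section over $k$.

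\section{Cuspidal functions}\label{s:cusp}
In this section $L$ is a local field containing $k_r$, with uniformizer $\varpi_L$. Put $K=G(\cO_L)$, and let $K_m$ be its congruence subgroups. We construct cuspidal functions that pick out one class in an elliptic stable class.

\subsection{}\label{ss:small}
Call an irreducible representation of $K$ \emph{cuspidal} if it has no nonzero $U(\cO_L)$-fixed vector for any unipotent radical $U$ of a proper standard parabolic subgroup. Call a class function cuspidal if it is a linear combination of cuspidal characters. Its extension by zero is then a cusp form on $G(L)$, because every parabolic subgroup is $K$-conjugate to a standard one.

\begin{defn*}
A point $a\in\fc(L)$ is \emph{small} if $T_a$ is elliptic and every conjugacy class with invariant $a$ has a representative $\gamma\in\cT(\cO_L)$. Here $\cT$ is a smooth model of the centralizer of $\gamma$, with connected fibers, such that the inclusion into $G$ extends over $\cO_L$.
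\end{defn*}

Smallness is an open condition. In an elliptic maximal torus, all strongly regular elements close to $1$ have small invariant. Indeed, the torus has finitely many stably conjugate embeddings up to conjugacy, and we can take for $\cT$ a deep congruence model.

We have $R(L)=G(L)^r$, and the product map matches $\sigma$-conjugacy classes with conjugacy classes. Suppose that a class function $h$ is supported on $K$-conjugates of groups $\cT(\cO_L)$ as above. Then
\[
\tilde h(g_1,\dots,g_r)=h(g_1\cdots g_r)\quad\text{on }K^r,\tag{1}
\]
and so the twisted orbital integrals of $\tilde h$ are the orbital integrals of $h$. To see (1), note that $\mathcal N$ and the product map are both bijections on classes. They agree on $(g,1,\dots,1)$ for $g\in\cT(\cO_L)$, since Lang's equation can then be solved in $\cT$.

\subsection{}\label{ss:cusp}
Here are the functions that we need.
\begin{lem*}
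Let $a$ be small, and let $\Omega$ be a sufficiently small compact open neighborhood of $a$ in $\fc(L)$. There are class functions $h$ on $K$ of the following two kinds, both satisfying \textup{(1)} and supported on elements with invariant in $\Omega$.
\begin{enumerate}
\item[(i)] For any given class with invariant $a$, a cuspidal $h$ whose orbital integral is nonzero on that class and zero on the other classes with invariant $a$. In this case $\tilde h$ is a cusp form in each variable.
\item[(ii)] An $h$ with $\mathrm O_\gamma(h)=1$ for all $\gamma$ with invariant in $\Omega$.
\end{enumerate}
\end{lem*}
\begin{proof}
Let $\gamma\in\cT(\cO_L)$ represent a class with invariant $a$, and let $T_\gamma$ be its centralizer. Lift $\Omega$ to a neighborhood of $\gamma$ in $\cT(\cO_L)$, and take a suitable multiple of the indicator function of its $K$-conjugates. Summing over the classes gives (ii).

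For (i), note that the differentials of the coroots are nonzero, because $G_{\mathrm{der}}$ is simply connected. Choose an $L$-rational linear form $Y$ on $\Lie T_\gamma$ that vanishes on none of them. Extend it by zero on the root spaces, and scale it to be integral. Its coadjoint stabilizer has identity component $T_\gamma$, so its orbit is closed.

We claim that $Y$ is nonzero on $\Lie U$, for the unipotent radical $U$ of any proper parabolic $L$-subgroup $P$. Suppose not. Contracting $Y$ by a cocharacter defining $P$ gives a point $Y_0$ of its orbit, fixed by that cocharacter, with $Y\in Y_0+(\Lie P)^\perp$. The connected stabilizer of $Y_0$ is then a maximal torus of $P$. The $U$-orbit of $Y_0$ is closed of dimension $\dim U$ in $Y_0+(\Lie P)^\perp$, so it contains $Y$. Hence $T_\gamma\subset P$, which contradicts ellipticity.

By compactness there is $c\geq0$ such that $Y$ maps each $K$-conjugate of each standard $\Lie U(\cO_L)$ onto an ideal containing $\varpi_L^c$. Let $\psi$ be a character of $L$ that is trivial on $\cO_L$ and not on $\varpi_L^{-1}\cO_L$. Write $\log$ for the standard isomorphism from $K_m/K_{2m}$ to the corresponding subquotient of the Lie algebra. For $m$ large, put
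\[
\theta(g)=\psi(\varpi_L^{-m-c-1}Y(\log g)),\qquad f(\gamma g)=\theta(g)\qquad(g\in K_m),
\]
and let $f$ vanish outside $\gamma K_m$. The character $\theta$ is nontrivial on the intersection of $K_m$ with each conjugate of $U(\cO_L)$. So $f$ integrates to zero over all sets $xU(\cO_L)y$, and it acts by zero on every non-cuspidal irreducible representation of $K$. Its average $h$ under conjugation is therefore cuspidal.

For $m$ large, $\gamma K_m$ consists of $K$-conjugates of elements of $\cT(\cO_L)$ close to $\gamma$. This gives (1), the support condition, and the vanishing on the other classes.

Finally, the orbit map of $\gamma$ is a closed immersion. So there is $c'$ such that, for large $m$, the condition $x^{-1}\gamma x\in\gamma K_m$ forces $x\in T_\gamma(L)K_{m-c'}$. For $x\in K_{m-c'}$ we have
\[
\log(\gamma^{-1}x^{-1}\gamma x)\equiv(1-\Ad\gamma^{-1})\log x\pmod{\varpi_L^{2m-2c'}},
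\]
and $Y$ kills the right side. Once $m\geq2c'+c+1$, the integrand of $\mathrm O_\gamma(f)$ is thus equal to $1$ on its support. So $\mathrm O_\gamma(h)>0$.
\end{proof}

\section{Counting points on moduli of shtukas}\label{s:sht}
We now turn to global fields. We let several legs of a shtuka degenerate at once, and we show that a cuspidal condition removes the non-compact part of the moduli stack. This yields a trace formula that is valid for every $r\geq1$.

\subsection{}\label{ss:global}
Let $X$ be a smooth projective geometrically connected curve over $k$, with function field $\bF$ and adeles $\bA$. A subscript $r$ denotes extension of scalars to $k_r$. Let $N$ be a finite set of places that contains a place $w$ of degree divisible by $r$. Put $X^\circ=X\smallsetminus N$, and write $\bW\supset\bW_r$ for the Weil groups of $X^\circ$ and $X^\circ_r$. For $v\in N$ fix an irreducible representation $\lambda_v$ of $G(\cO_v)$, with character $h_v$. We assume that $\lambda_w$ is cuspidal, and we put $\lambda=\bigotimes_v\lambda_v$.

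The local degrees, weighted by the degrees of the places over $k_r$, sum to a map $G(\bA_r)\to\pi_1(G)$ that is trivial on $G(\bF_r)$. Evaluating the central cocharacters of $G$ at a fixed idele of $\bF$ of nonzero degree gives a lattice $\Xi$. It maps injectively to $\pi_1(G)$ with finite cokernel. For $f\in C_c^\infty(G(\bA_r))$, put
\[
J(f)=\int_{\Xi G(\bF_r)\backslash G(\bA_r)}\ \sum_{\delta\in G(\bF_r)}f(x^{-1}\delta\sigma(x))\,dx .
\]
The integrand will have compact support in all the cases that we consider.

\subsection{}\label{ss:inputs}
A shtuka is a $G$-bundle $E$ with an isomorphism $\varphi:\sigma^*E\dashrightarrow E$ away from its legs. For a finite set $I$ and a representation $V$ of $\Gh^I$, consider the stack of shtukas over $(X^\circ)^I$, modulo $\Xi$. It carries the Satake sheaf of $V$ and the local system $\cL_\lambda$ given by the level structures at $N$. We use two theorems.

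\begin{enumerate}
\item[(i)] (V.~Lafforgue \cite{Laf18}, Xue \cite{Xue20}.) The compactly supported direct images on $(X^\circ)^I$ of the tensor product of these sheaves are ind-lisse. Their stalks $H^j_{I,V}$ carry an action of $\bW^I$ that induces the monodromy action. They are functorial in $V$. Each map $I\to I'$ gives an equivariant fusion isomorphism from $H^j_{I,V}$ to $H^j_{I',V|\Gh^{I'}}$, compatibly with composition.
\item[(ii)] (Eteve--Xue \cite{EX24}, for one leg; see also Salmon \cite{Sal23}.) Let $\mathcal G$ be a generically reductive parahoric group scheme over a smooth projective curve over $k$. Consider $\mathcal G$-shtukas with one leg, over the trait at a closed point. On the generic fiber take a Satake sheaf, tensored with the direct image of $\Ql$ from any finite level at that point. Then the compactly supported direct image of this sheaf commutes with nearby cycles.
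\end{enumerate}

\subsection{}\label{ss:degen}
Choose $t\in\bF$ whose divisor of zeros $D$ is reduced and strictly contains $N$. By Riemann--Roch, we can make $D$ contain any given finite set of places, and make $t$ approximate given uniformizers there. Put $I=D(\bar k)$. For $x\in I$, the equation $t=\zeta$ defines a $\bar k[[\zeta]]$-point of $X$ through $x$.

Given irreducible representations $(V_x)_{x\in I}$, let $\Sht$ be the stack over $\bar k[[\zeta]]$ of shtukas with these legs, bounded by the $V_x$. We realize the quotient by $\Xi$ by restricting the degree of $E$ to a finite set of representatives. Write $\cF$ for the sheaf of \ref{ss:inputs} on the generic fiber, and $\Sht_0$ for the special fiber. Take $m$ large enough for $\lambda$.

\begin{prop*}\hfill
\begin{enumerate}
\item[(i)] We have canonically $H^j_{I,\boxtimes V_x}=H^j_c(\Sht_0,R\Psi\cF)$.
\item[(ii)] Let $\Sht'\to\Sht$ be the torsor of trivializations of $E$ along $(t(t-\zeta))^n=0$. For $n$ large there is a smooth map $\Sht'\to\prod_x\cY_{m,V_x}$, the product being taken over $\bar k[[\zeta]]$. It identifies the pullback of $\cF$ with that of $(\boxtimes_x\cS_{V_x})\boxtimes\cL_\lambda$.
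\end{enumerate}
\end{prop*}
\begin{proof}
Let $\mathcal G$ be the Weil restriction of $G\times X$ along $t:X\to\mathbb P^1$. It is parahoric, and it is reductive near $0$. A $\mathcal G$-shtuka with one leg at $\zeta$ is a $G$-shtuka with legs at $t^{-1}(\zeta)$. Over $\bar k((\zeta))$, the sheaf $\cF$ is a direct summand of a sheaf as in \ref{ss:inputs}(ii). Namely, take the level $m\cdot0$ and the representation of the $L$-group induced from $\boxtimes V_x$. This gives (i).

For (ii), let $\iota$ be the trivialization. The map sends $(E,\varphi,\iota)$ to the restrictions of $(\sigma^*E,\iota^{-1}\varphi,\sigma^*\iota|_{mD})$ near the points $x$. It is well defined because a deep enough congruence subgroup acts trivially on $\cY_{m,V_x}$. The statement about sheaves holds because level structures are the solutions of Lang's equation for the matrix of $\varphi$ along $mD$.

Smoothness follows by the usual argument \cite[\S2]{Laf18}. Replace $(\sigma^*E,\sigma^*\iota|_{mD})$ by an arbitrary point of $\Bun_{G,mD}$. By gluing, the resulting Hecke stack is smooth over $\Bun_{G,mD}\times\prod_x\cY_{m,V_x}$. Over a square-zero thickening, the Frobenius pullback of $(E,\iota|_{mD})$ depends only on its reduction. So a lifting problem for our map is a lifting problem for this smooth map.
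\end{proof}

\subsection{}\label{ss:vanish}
The next lemma is the reason for the cuspidal condition. Write $\mathrm{pr}:\Sht_0\to\Bun_{G,\bar k}$ for the map that forgets $\varphi$. It is representable and of finite type.

\begin{lem*}
Suppose that $V_x$ is trivial for all $x$ above $w$. Then $\mathrm{pr}_!R\Psi\cF$ vanishes outside a quasi-compact open substack.
\end{lem*}
\begin{proof}
By reduction theory \cite{Har69}, each $G$-bundle $E$ has a $B$-reduction whose line bundles $L_\alpha$, for $\alpha$ simple, have degrees bounded below by a constant. The bundles of given degree for which these degrees are also bounded above form a quasi-compact family. So we may assume that $\deg L_\alpha$ is as large as we like for some $\alpha$. Let $P$ be the corresponding maximal parabolic subgroup, $U$ its unipotent radical, and $E_P$ the induced reduction. We must show that $R\Psi\cF$ has no compactly supported cohomology on the fiber over $E$.

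First, every $\varphi$ in this fiber carries $\sigma^*E_P$ to $E_P$. To see this, consider the Weyl module of a fundamental weight $\omega$ attached to $\alpha$. Its other weights are at most $\omega-\alpha$. So the quotient of the associated vector bundle by $L_\omega$ is filtered by line bundles of degree much smaller than $\deg L_\omega$. Since $\varphi$ has bounded poles, it maps $\sigma^*L_\omega$ into $L_\omega$ at the generic point, which proves the claim. If we trivialize $E_P$ along $mw$, the matrix $g$ of $\varphi$ there lies in $P_{(m)}$.

Next, the unipotent radical of $\mathrm{Aut}(E_P)$ is filtered by line bundles of large degree. Let $\mathcal U$ be the group of its global sections that are trivial along $2n(D-w)$. Since the relevant groups $H^1$ vanish, $\mathcal U$ surjects onto $U_{(m)}$ at $w$, and the kernel is an affine space. The group $\mathcal U$ acts freely on the fiber by $\varphi\mapsto u\varphi$. This action does not move the images in $\cY_{m,V_x}$ for $x$ not above $w$. By Proposition \ref{ss:degen}(ii), the restriction of $R\Psi\cF$ to an orbit is thus a constant complex tensored with the pullback of $\cL_{\lambda_w}$ from $U_{(m)}g$. It suffices to show that $R\Gamma_c(U_{(m)}g,\cL_{\lambda_w})=0$.

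The Lang covering of $U_{(m)}g$ is induced from the Lang covering for $P_{(m)}$. The latter is a finite union of cosets of $U_{(m)}$. The group $U_{(m)}(k)$ acts on it through the connected group $U_{(m)}$, hence trivially on its cohomology. So the cohomology of the whole covering is generated by $U_{(m)}(k)$-fixed vectors, and it has no cuspidal constituent.
\end{proof}

\subsection{}\label{ss:finite}
Fix a faithful representation $V_0$ of $\Gh$.
\begin{cor*}\hfill
\begin{enumerate}
\item[(i)] The space $\bigoplus_jH^j_{I,V}$ is finite-dimensional for all $I$ and $V$.
\item[(ii)] For each $v\in N$ there is an open subgroup $P_v$ of the wild inertia group at $v$ that acts unipotently on $H^j_{\{1,2\},V_0\boxtimes V'}$ through the first factor, for all $j$ and all $V'$.
\end{enumerate}
\end{cor*}
\begin{proof}
For (i), fusion reduces us to one leg. Put it at a point of $D$ outside $N$, and apply \ref{ss:degen} and \ref{ss:vanish}.

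For (ii), put a constituent of $V_0$ at a point above $v$, and a constituent of $V'$ at a point outside $N$. By Proposition \ref{ss:degen}(ii), $R\Psi\cF$ is smooth-locally the external product of $\cS_{V'}$ with a constructible complex that does not depend on $V'$. Let $P_v$ act trivially on the cohomology sheaves of that complex, and use Proposition \ref{ss:degen}(i).
\end{proof}

\subsection{}\label{ss:count}
Let $S\subset N\smallsetminus\{w\}$ be a set of places of degree $1$. Choose irreducible representations $V_y$ for finitely many places $y$ of $X_r^\circ$, and let $t$ vanish at these places. Put $V_x=V$ for $x\in S$, put $V_x=V_y$ for $x$ above $y$, and let the other $V_x$ be trivial.

This family is invariant under $\sigma^r$. So $(\Sht,\cF)$ descends to $k_r[[\zeta]]$, by means of the fusion isomorphisms for permutations of $I$. View $\tau$ in the Weil group of $k((\zeta))$ through $\zeta=\varpi$. It then acts on $H^j_{I,\boxtimes V_x}$. For $o\in S$, the coordinate $t$ turns $\tau$ into an element $\tau_o$ of the Weil group of $\bF_o$. Write $\mathsf T_y$ for the Satake function of $V_y$ at $y$.

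\begin{prop*}
If $\sum_x[V_x]=0$, then
\[
\sum_j(-1)^j\tr(\tau|H^j_{I,\boxtimes V_x})=
J\Big(\bigotimes_{o\in S}\phi^V_{\tau_o,h_o}\otimes\bigotimes_{v\in N\smallsetminus S}\tilde h_v\otimes\bigotimes_y\mathsf T_y\Big),
\]
with the unit of the spherical Hecke algebra at all other places.
\end{prop*}
\begin{proof}
By \ref{ss:degen} and \ref{ss:vanish}, the left side is a trace on the cohomology of an open substack of $\Sht_0$ of finite type. Apply the Grothendieck--Lefschetz formula to $R\Psi\cF$, with the Weil structure given by $\tau$. The fibers of $\mathrm{pr}$ outside this substack contribute zero to the count.

We have $\Bun_G(k_r)=G(\bF_r)\backslash G(\bA_r)/\prod_yG(\cO_y)$. The $k_r$-points of $\Sht_0$ above the class of $x\in G(\bA_r)$ are the elements $\delta\in G(\bF_r)$ whose local matrices $x^{-1}\delta\sigma(x)$ satisfy the bounds. By Proposition \ref{ss:degen}(ii) and the K\"unneth formula for nearby cycles \cite[4.7]{Ill94}, the trace on the stalk is a product of local factors.

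The factor is $\varepsilon_V\phi^V_{\tau_o,h_o}$ at $o\in S$, and it is $\tilde h_v$ at $v\in N\smallsetminus S$. At a place $y$ of degree $d$, the geometric permutation of the $d$ factors would give $\varepsilon_{V_y}\mathsf T_y$. The sign in the commutativity constraint of the Satake category contributes a further $\varepsilon_{V_y}^{d-1}$. So the total sign is $\prod_x\varepsilon_{V_x}$, which is $1$ because $\sum_x[V_x]=0$.
\end{proof}

\section{From Frobenius elements to the Weil group}\label{s:exc}
In this section we show that $\phi^V_{\tau,h}$ and $z^V_{\tau,r}*\tilde h$ are interchangeable in the distribution $J$. The main step is to view the traces of \ref{ss:count} as the values of a linear form on an algebra generated by Frobenius traces.

\subsection{}\label{ss:algebra}
Fix open subgroups $P_v$ of the wild inertia groups at the places $v\in N$. Let $\sP$ be the set of continuous homomorphisms $\bW_r\to\Gh(\Ql)$ that are defined over a finite extension of $\mathbb Q_\ell$ and trivial on all $\bW$-conjugates of the $P_v$. We measure degrees in $\bW_r$ relative to $k_r$. For $\gamma\in\bW_r$ of degree $d>0$ and $V'$ irreducible, define a function on $\sP$ by
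\[
e_{\gamma,V'}(\rho)=\tr(\rho(\gamma)|V').
\]
Let $\sR$ be the $\Ql$-algebra generated by these functions. Unramified twists by the center of $\Gh$ grade $\sR$ by $\pi_1(G)$, and $e_{\gamma,V'}$ has degree $d[V']$. A \emph{Frobenius monomial} is a product $\prod_ye_{\mathrm{Frob}_y,V_y}$ over finitely many distinct places $y$ of $X^\circ_r$ that are split over $\bF$.

\begin{lem*}
Each graded piece of $\sR$ is spanned by Frobenius monomials.
\end{lem*}
\begin{proof}
The Frobenius monomials are homogeneous and span a subalgebra $\sR'$. We must show that $e_{\gamma,V'}\in\sR'$.

The Weil sheaves $V'\circ\rho$ for $\rho\in\sP$ have bounded rank and bounded Swan conductors. Deligne's finiteness theorem \cite{EK12} says that there are only finitely many irreducible lisse Weil sheaves with such bounds, up to unramified twist. So there is a lisse \'etale sheaf $\mathcal M$ on $X_r^\circ$ such that each constituent of each $V'\circ\rho$ is a twist of a constituent of $\mathcal M$.

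Choose elements $g_1,\dots,g_u$ of the geometric fundamental group whose images form a basis of the span of that group in $\End(\mathcal M_{\bar\eta})$. They still do so after a small perturbation. Let $\gamma$ have large degree $d$. By the Chebotarev theorem, there are Frobenius elements $\mathrm{Frob}_{y_i}$, at places of degree exactly $d$, that lie as close to $g_i\gamma$ as this requires. We may take the $y_i$ split over $\bF$, since only $O(q^{rd/2})$ places of degree $d$ are not. Then $\gamma=\sum_ic_i\mathrm{Frob}_{y_i}$ in $\End(\mathcal M_{\bar\eta})$ for some scalars $c_i$. All terms have the same degree, so the relation survives unramified twisting. Hence
\[
e_{\gamma,V'}=\sum_ic_i\,e_{\mathrm{Frob}_{y_i},V'}\in\sR'.
\]

Now let $\gamma$ have any positive degree, and put $n=\dim V'$. For $A\in\GL(V')$ and integers $m_0,\dots,m_n$, the vanishing of $\bigwedge^{n+1}V'$ gives the Frobenius identity
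\[
\sum_{s\in\mathfrak S_{n+1}}\mathrm{sgn}(s)\prod_{\text{cycles }C\text{ of }s}\tr\big(A^{\sum_{i\in C}m_i}\big)=0 .
\]
Take $m_1=\dots=m_n=M$ and $m_0=1-nM$. The identity then expresses $n!\tr(A)$ as a polynomial in traces $\tr(A^m)$ with $|m|\geq M-1$. For $A=\rho(\gamma)$, these traces are the values of $e_{\gamma^{|m|},V'}$ or $e_{\gamma^{|m|},V'^\vee}$. Those lie in $\sR'$ when $M$ is large.
\end{proof}

\subsection{}\label{ss:chi}
From now on the groups $P_v$ are contained in those of Corollary \ref{ss:finite}.

\begin{prop*}
There is a linear form $\chi$ on $\sR$, independent of $t$, $S$ and the $V_y$, such that in the situation of \ref{ss:count} we have
\[
\sum_j(-1)^j\tr(\tau|H^j_{I,\boxtimes V_x})=\chi\Big(\prod_{o\in S}e_{\tau_o,V}\prod_ye_{\mathrm{Frob}_y,V_y}\Big).
\]
\end{prop*}
\begin{proof}
Let $\mathscr B$ be the coordinate ring of the affine scheme of abstract homomorphisms $\bW\to\Gh$. Put $M^j=H^j_{\{0\},\cO(\Gh)}$. Fusion identifies $M^j\otimes V'$ with $H^j_{\{0,1\},\cO(\Gh)\boxtimes V'}$, on which $\bW$ acts through the leg $1$. The matrix coefficients of these actions make $M^j$ a $\Gh$-equivariant $\mathscr B$-module. For all $I$ and all representations $V'$ of $\Gh^I$, we then have
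\[
H^j_{I,V'}=(M^j\otimes V')^{\Gh},
\]
compatibly with fusion, and $\bW^I$ acts on the right side through the universal homomorphism. This construction is due to Drinfeld \cite[\S6]{LZ18}. It uses only the formal properties in \ref{ss:inputs}(i).

\emph{Simple subquotients.} Let $Q$ be a simple equivariant subquotient of $M^j$. It is finitely generated, and its isotypic components are finite-dimensional by Corollary \ref{ss:finite}(i). So $\mathscr B^{\Gh}$ acts on $Q$ through a character, with kernel $\mathfrak m$. By the theory of pseudocharacters \cite[\S11]{Laf18}, \cite[Theorem 4.5]{BHKT19}, this character is evaluation at a semisimple homomorphism $\rho$. The orbit $\Gh/C_\rho$ of $\rho$ is closed, and the centralizer $C_\rho$ is reductive.

Since taking invariants is exact, the ideal $\mathfrak a$ of this orbit contains every proper $\Gh$-stable ideal containing $\mathfrak m$. In particular it contains the annihilator of $Q$. Nakayama's lemma then excludes $\mathfrak aQ=Q$, so $\mathfrak aQ=0$. Thus $Q$ corresponds to an irreducible representation $\xi$ of $C_\rho$, and
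\[
(Q\otimes V')^{\Gh}=(\xi\otimes V')^{C_\rho}.
\]

Fix $V'$. By finite-dimensionality, $M^j$ has a finite filtration whose graded pieces are either simple or killed by the exact functor $(-\otimes V')^{\Gh}$. Let $m^j(\rho,\xi)$ be the number of occurrences of $(\rho,\xi)$. By the Schreier refinement theorem, it does not depend on the filtration or on $V'$, as long as $(\xi\otimes V')^{C_\rho}\ne0$. Put $m=\sum_j(-1)^jm^j$.

Suppose that $m^j(\rho,\xi)\neq0$, and choose a representation $V'$ of $\Gh$ with $(\xi\otimes V')^{C_\rho}\ne0$. Then $\End_{C_\rho}(V_0)$, on which $\bW$ acts by left multiplication through $\rho$, is a subquotient of $H^j_{\{1,2\},V_0\boxtimes(V_0^\vee\otimes V')}$. So $\rho$ is continuous and defined over a finite extension of $\mathbb Q_\ell$. By Corollary \ref{ss:finite}(ii), the finite groups $\rho(P_v)$ are unipotent, hence trivial.

\emph{The linear form.} For $s\in C_\rho$, we therefore get an element $\rho_s\in\sP$ by putting $\rho_s(\gamma)=s^{\deg\gamma}\rho(\gamma)$. Write $\int_{C_\rho}$ for the invariant mean on regular functions on $C_\rho$, and define
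\[
\chi(e)=\sum_{(\rho,\xi)}m(\rho,\xi)\int_{C_\rho}\tr(s|\xi)\,e(\rho_s)\,ds .
\]
If $e=\prod_ie_{\gamma_i,V_i}$, then $s\mapsto e(\rho_s)$ is a sum of matrix coefficients of $\bigotimes_iV_i^{\otimes\deg\gamma_i}$. So only finitely many terms are nonzero.

The element $\tau$ acts on $H^j_{I,\boxtimes V_x}$ as the permutation of $I$ given by Frobenius over $k_r$, composed with an element of $\bW^I$. Each component of that element lies in $\bW_r$ and has degree $1$. Along a cycle of length $d$, the product $\gamma$ of the components is the image of $\tau^d$. So $\gamma$ is conjugate in $\bW_r$ to $\tau_o$ for the cycle at $o$, and to $\mathrm{Frob}_y$ for the cycle at $y$. The trace of this operator on $(\xi\otimes\bigotimes_xV_x)^{C_\rho}$ is
\[
\int_{C_\rho}\tr(s|\xi)\prod_{\text{cycles}}\tr(s^d\rho(\gamma)|V_x)\,ds .
\]
Since $s^d\rho(\gamma)=\rho_s(\gamma)$, summing over $(\rho,\xi)$ gives the result.
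\end{proof}

By linearity we obtain a form $\chi$ for arbitrary class functions $h_v$ with $h_w$ cuspidal. Its values on the monomials of degree $0$ in the proposition are given by the right side of Proposition \ref{ss:count}.

\subsection{}\label{ss:spectral}
Let $f\in C_c^\infty(G(\bA_r))$ be spherical outside $N$, and a cusp form at some place above $w$. Then $f$ maps the functions on $\Xi G(\bF_r)\backslash G(\bA_r)$ into a finite-dimensional space of cusp forms, and cusp forms have compact support. Compose this operator with the action of $\sigma$. Write $J_\rho(f)$ for the trace of the diagonal block of the composite on the summand $\mathcal A_\rho$ of \ref{ss:rec}(iii). If $f$ has degree $0$, then integrating the kernel gives
\[
J(f)=\sum_\rho J_\rho(f).\tag{2}
\]
The nontrivial elements of $\Xi$ do not contribute, since they have nonzero degree.

By \ref{ss:rec}(iii), convolving $f$ with $\mathsf T_y$ multiplies $J_\rho(f)$ by $e_{\mathrm{Frob}_y,V_y}(\rho)$. Convolving $f$ with $z^V_{\tau_o,r}$ at a place $o$ of degree $1$ multiplies it by $e_{\tau_o,V}(\rho)$. Only finitely many $\rho$ occur, and we shrink the $P_v$ so that they lie in $\sP$.

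\subsection{}\label{ss:zero}
Put $\Delta=\phi^V_{\tau,h}-z^V_{\tau,r}*\tilde h$. Let $o_1,\dots,o_n\in N\smallsetminus\{w\}$ be distinct places, with $n\geq1$ and with given $k$-isomorphisms $\bF_{o_i}\cong F$. Take $h_{o_i}=h$, and assume that $h_w$ is cuspidal and satisfies (1).

\begin{prop*}
For every spherical function $f^N$ outside $N$ of degree $-n[V]$, we have
\[
J\Big(\Delta^{\otimes n}\otimes\bigotimes_{v\in N\smallsetminus\{o_1,\dots,o_n\}}\tilde h_v\otimes f^N\Big)=0 .
\]
\end{prop*}
\begin{proof}
Let $e_i\in\sR$ be the function $e_{\tau,V}$ formed at $o_i$. For $S\subset\{o_1,\dots,o_n\}$, let $f_S$ be the function whose components are $\phi^V_{\tau,h}$ on $S$, $\tilde h_v$ on $N\smallsetminus S$, and the unit elsewhere. We claim that
\[
\sum_\rho e(\rho)J_\rho(f_S)=\chi\Big(e\prod_{o_i\in S}e_i\Big)\tag{3}
\]
for all $e\in\sR$ of degree $-\#S\cdot[V]$.

By Lemma \ref{ss:algebra}, we may assume that $e$ is a Frobenius monomial. Choose $t$ vanishing at its places and very close to $\varpi$ at each $o_i$. By Krasner's lemma, we can make the element $\tau_{o_i}$ of \ref{ss:count} as close to $\tau$ as we like. Now $\phi^V_{\tau,h}$ is locally constant in $\tau$. So is $e_{\tau,V}$, by the monodromy theorem applied to the sheaf $\mathcal M$ in the proof of Lemma \ref{ss:algebra}. Hence (3) follows from (2) and Propositions \ref{ss:count} and \ref{ss:chi}.

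Let $e_0\in\sR$ be the Satake transform of $f^N$. Apply (3) to $e=e_0\prod_{o_i\notin S}e_i$. The left side is the value of $J$ on the function with components $\phi^V_{\tau,h}$ on $S$, $z^V_{\tau,r}*\tilde h$ at the other $o_i$, and the remaining components as in the statement. The right side is $\chi(e_0e_1\cdots e_n)$, which does not depend on $S$. The alternating sum over $S$ therefore vanishes.
\end{proof}

\section{Twisted orbital integrals}\label{s:B}
In this section we prove Theorem B. We show that if $\Delta$ had a nonzero twisted orbital integral, then the distribution in Proposition \ref{ss:zero} would be nonzero on a suitable curve.

\subsection{}\label{ss:TN}
For a torus over a local field, Tate--Nakayama duality identifies $H^1$ with the torsion in the Galois coinvariants of the cocharacter lattice. For $a\in\fc(\bF)$, it gives an exact sequence
\[
H^1(\bF,T_a)\to\bigoplus_vH^1(\bF_v,T_a)\to X_*(T_a)_{\Gal_\bF,\mathrm{tors}}\to H^2(\bF,T_a)\to\bigoplus_vH^2(\bF_v,T_a),
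\]
whose first map has finite kernel.

Suppose that $T_a$ is elliptic at a place $w$. Since $\pi_1(G)$ is torsion-free, the torsion in the coinvariants is the image of the coroot lattice, both at $w$ and globally. So $H^1(\bF_w,T_a)$ surjects onto the middle term. It follows that:
\begin{enumerate}
\item[(i)] the map $H^1(\bF,T_a)\to\bigoplus_{v\ne w}H^1(\bF_v,T_a)$ is surjective with finite kernel;
\item[(ii)] the map $H^2(\bF,T_a)\to\bigoplus_vH^2(\bF_v,T_a)$ is injective.
\end{enumerate}

\subsection{}\label{ss:elliptic}
Our global torus has to be elliptic at $w$, and it has to carry a prescribed character of a local group $H^1$. The following lemma shows that these two demands are compatible.

\begin{lem*}
Let $\Gamma_0\subset W$ be the image of a continuous homomorphism from $\Gal_F$, and let $\kappa_0$ be a character of $(X_*)_{\Gamma_0,\mathrm{tors}}$. There exist a group $\Gamma_0\subset\Gamma\subset W$, a character $\kappa$ of $(X_*)_\Gamma$ inducing $\kappa_0$, and a continuous homomorphism $\Gal_{F_r}\to\Gamma$ whose image fixes no nonzero vector in the span of the roots.
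\end{lem*}
\begin{proof}
Extend $\kappa_0$ to a unitary character of $(X_*)_{\Gamma_0}$, and write it as $\exp(2\pi i\langle x,-\rangle)$ with $x\in X^*\otimes\mathbb R$. Then $\Gamma_0$ lifts to a subgroup of $X^*\rtimes W$ that fixes $x$. It stabilizes the closed facet of $x$ for the hyperplanes $\langle-,\alpha^\vee\rangle\in\mathbb Z$. This facet is the product of the $W$-fixed subspace and one simplex for each irreducible factor of the root system.

In each simplex, replace the component of $x$ by the barycenter of one $\Gamma_0$-orbit of vertices. This moves $x$ along a segment of $\Gamma_0$-fixed points. So the character $\kappa$ attached to the new $x$ still induces $\kappa_0$.

Let $\Phi_x$ be the set of roots with $\langle x,\alpha^\vee\rangle\in\mathbb Z$, let $W_x$ be its Weyl group, and put $\Gamma=W_x\Gamma_0$. This group fixes $\kappa$. In the span of the roots, the $W_x$-fixed vectors are those parallel to the facet of $x$. The group $\Gamma_0$ permutes the vertices of each factor of that facet transitively. So $\Gamma$ fixes no nonzero vector in this span.

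Write $\Gamma=W_x\rtimes A$, where $A$ preserves a basis of $\Phi_x$. The stabilizer of $x$ in the affine Weyl group is $W_x$, so $A$ embeds in the quotient of $X^*$ by the root lattice. Thus $A$ is an abelian quotient of $\Gal_F$, that is, a quotient of $F^\times$. Both $F^\times$ and $F_r^\times$ are the product of $\mathbb Z\times\mathbb Z_p^{\mathbb N}$ and the units of the residue field. Hence $A$ is also a quotient of $F_r^\times$, and so of $\Gal_{F_r}$.

This defines a quasi-split group over $F_r$ with character lattice $X^*$ and roots $\Phi_x$. Like every reductive group over a nonarchimedean local field, it has an elliptic maximal torus \cite[\S2.4]{DeB06}. The Galois action on that torus is a homomorphism to $\Gamma$ with the same fixed vectors as $\Gamma$.
\end{proof}

\subsection{}
We can now isolate a single twisted orbital integral.

\begin{proof}[Proof of Theorem B]
Suppose that $\TO_{\delta_0}(\Delta)\ne0$ for some $\delta_0$ with invariant $a_0\in\fc(F)$. Then there is a character $\kappa_0$ of $H^1(F,T_{a_0})$ with $\sum_c\kappa_0(c)\TO_{(\delta_0)_c}(\Delta)\neq0$. Apply Lemma \ref{ss:elliptic} to $\kappa_0$ and to the Galois action on $T_{a_0}$.

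\emph{Globalization.} Consider the smooth geometrically connected $k$-variety
\[
\mathcal Z=R^\sr\times_\fc(T^\sr/\Gamma).
\]
A point $z\in\mathcal Z(L)$ consists of an element $\delta$, with invariant $a$, and a reduction to $\Gamma$ of the $W$-torsor defining $T_a$. So $\kappa$ gives a character of $X_*(T_a)_{\Gal_L}$, compatibly with extensions of $L$. For $z\in\mathcal Z(F)$, put
\[
\Theta(z)=\sum_{c\in H^1(F,T_a)}\kappa(c)\TO_{\delta_c}(\Delta).
\]
This function is locally constant. By construction, the open set $\Omega_o\subset\mathcal Z(F)$ on which it is nonzero is nonempty.

Let $\Omega_w\subset\mathcal Z(F_r)$ be the open set of points with small invariant. It is nonempty too. Indeed, the homomorphism $\Gal_{F_r}\to\Gamma$ twists $T$ into a torus whose strongly regular points give points of $T^\sr/\Gamma$. Steinberg's section embeds this torus in $G$ as an elliptic maximal torus. Take $\delta=(\gamma,1,\dots,1)$ for a strongly regular $\gamma$ in it that is close to $1$.

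The field $k(\varpi)$ has a place $o$ with completion $F$, and another place $w_0$ with completion isomorphic to $F_r$. By Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB89}, there is a finite separable extension $\bF$ in which $o$ and $w_0$ split completely, and a point $z\in\mathcal Z(\bF)$ that lies in $\Omega_o$ at all places above $o$ and in $\Omega_w$ at all places above $w_0$. Let $\delta\in R(\bF)$ be its image, with invariant $a$.

At finitely many of the other places $v$ we have $\delta\notin R^\sr(\cO_v)$. Using Krasner's lemma, enlarge $\bF$ so that $T_a$ splits at every place above these, while $o$ and $w_0$ remain completely split. The constant field of $\bF$ is $k$, because $o$ splits. Let $N$ consist of the places $o_1,\dots,o_n$ above $o$ and the places $w=w_1,\dots,w_n$ above $w_0$.

\emph{The test function.} Take $f_{o_i}=\Delta$. For $v\notin N$, let $f_v$ be the indicator function of $R(\cO_v)\delta R(\cO_v)$. By Lemma \ref{ss:cusp}(i), we can choose cuspidal functions $h_{w_i}$ satisfying (1) such that $f_{w_i}=\tilde h_{w_i}$ has
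\[
\TO_{\delta_c}(f_{w_i})=\kappa(c)^{-1}\qquad\text{for all }c\in H^1(\bF_{w_i},T_a).
\]
The element $\delta$ has degree $[V]$ at each $o_i$, and total degree $0$ above each $w_i$. So $f^N$ has degree $-n[V]$ by the product formula, and Proposition \ref{ss:zero} gives $J(f)=0$.

The invariants of the elements that contribute to $J(f)$ lie in $(T/W)(\bF)$ and in a fixed compact subset of $(T/W)(\bA)$. So they form a finite set. After shrinking the support of $h_w$, only $a$ remains. Hence
\[
J(f)=\vol\big(\Xi T_a(\bF)\backslash T_a(\bA)\big)\sum_{c\in H^1(\bF,T_a)}\prod_v\TO_{\delta_c}(f_v),
\]
and the volume is finite because $T_a$ is elliptic.

For $v\notin N$, the factor at $v$ is positive if $c_v=0$ and zero otherwise. This is clear if $T_a$ splits at $v$. If not, then $\delta\in R^\sr(\cO_v)$. Any element of $R(\cO_v)$ with invariant $a$ is then $\sigma$-conjugate to $\delta$ by Lang's theorem, since the transporter is a torsor under a torus over $\cO_v$.

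So the sum runs over the finite group of classes $c$ that are trivial outside $N$. For these, the exact sequence of \ref{ss:TN} gives $\prod_i\kappa(c_{w_i})^{-1}=\prod_i\kappa(c_{o_i})$. By \ref{ss:TN}(i), this group surjects onto $\prod_iH^1(\bF_{o_i},T_a)$. Therefore $J(f)$ is a positive multiple of $\prod_i\Theta(z_{o_i})$. This product is nonzero, which is a contradiction.
\end{proof}

\section{Transfer}\label{s:A}
In this section we deduce Theorem A. By Theorem B, it remains to show that
\[
\STO_{a}(z^V_{\tau,r}*\tilde h)=\SO_{a}(z^V_\tau*h)\tag{4}
\]
for all $a\in\fc(F)$. We compare $J$ with its analogue $J^1$ for $r=1$, and we use Lemma \ref{ss:algebra} once more.

\subsection{}\label{ss:stabilize}
Let $w'$ be a place of $\bF$ of degree divisible by $r$, and let $h_{w'}$ be as in Lemma \ref{ss:cusp}(ii).

\begin{lem*}
There are constants $C_a>0$, indexed by the $a\in\fc(\bF)$ that are small at $w'$, such that
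\[
J(f)=\sum_aC_a\prod_v\STO_a(f_v)\qquad\text{and}\qquad J^1(f^1)=\sum_aC_a\prod_v\SO_a(f^1_v)
\]
for all factorizable $f$ and $f^1$ with $f_{w'}=\tilde h_{w'}$ and $f^1_{w'}=h_{w'}$.
\end{lem*}
\begin{proof}
Only finitely many invariants $a$ contribute, and they are small at $w'$. If $R_a(\bF)$ is nonempty, then the contribution of $a$ is a volume times a sum over $H^1(\bF,T_a)$. The orbital integral at $w'$ does not depend on the class. So \ref{ss:TN}(i) turns the contribution into $C_a\prod_v\STO_a(f_v)$, where $C_a$ depends on $T_a$ and not on $r$.

Now suppose that $R_a(\bF)$ is empty. Since $H^1(\bF,R)$ is trivial, the gerbe $[R_a/R]$ has a nonzero class in $H^2(\bF,T_a)$. By \ref{ss:TN}(ii), $R_a(\bF_v)$ is empty for some $v$, so the product vanishes as well.
\end{proof}

\subsection{}
We finish by globalizing a given stable class.

\begin{proof}[Proof of Theorem A]
Let $a_0\in\fc(F)$. Both sides of (4) are locally constant, and both vanish at $a_0$ unless it has degree $r[V]$. So assume that it does. Take $\bF=k(\varpi)$, with the place $o$ at $\varpi=0$. Call a place \emph{split} if its degree is divisible by $r$. Let $N=\{o,w,w'\}$, where $w$ and $w'$ are two further split places.

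We choose $a\in\fc(\bF)$ that is close to $a_0$ at $o$, small at $w$ and $w'$, and in $(T/W)(\cO_v)$ at every non-split $v\notin N$. For the affine coordinates on $T/W$, use strong approximation with a pole at one more split place. For a coordinate in $\mathbb G_m$, start with any function that approximates the given values on $N$. Its divisor outside $N$ has degree divisible by $r$. By the Chebotarev theorem, that divisor is equivalent, in a ray class group of large conductor supported on $N$, to a difference of two split places. Modify the function accordingly.

Take $h_o=h$. Choose $h_w$ as in Lemma \ref{ss:cusp}(i) and $h_{w'}$ as in Lemma \ref{ss:cusp}(ii), both for the invariant $a$. Put $f=\tilde h_o\otimes\tilde h_w\otimes\tilde h_{w'}$ and $f^1=h_o\otimes h_w\otimes h_{w'}$, with units elsewhere. By Lemma \ref{ss:lang}, $f^1_v$ is a transfer of $f_v$ for all $v$. At a split place, $g_1*\dots*g_r$ is a transfer of $g_1\otimes\dots\otimes g_r$. So Lemma \ref{ss:stabilize} and (2) give
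\[
\sum_\rho e(\rho)J_\rho(f)=\sum_{\rho^1}e(\rho^1|_{\bW_r})J^1_{\rho^1}(f^1)\tag{5}
\]
for all Frobenius monomials $e$ of degree $0$. Here $\rho^1$ runs over parameters for $\bF$, and the $P_v$ are chosen so that $\sP$ contains all the parameters that occur. By Lemma \ref{ss:algebra}, equation (5) holds for all $e\in\sR$ of degree $0$.

Let $\gamma\in G(\bF)$ be the image of $a$ under Steinberg's section. For $v\notin N$, let $g_v$ be the indicator function of $G(\cO_v)\gamma G(\cO_v)$. Then $\SO_a(g_v)>0$, and $g_v$ is the unit unless $v$ is split. For each split $v$, place $g_v$ at one place of $\bF_r$ above $v$. Let $e_0\in\sR$ be the Satake transform of the resulting function. The product formula for $\gamma$ shows that $e_0e_{\tau,V}$ has degree $0$.

Apply (5) to $e=e_0e_{\tau,V}$, and use (2) and Lemma \ref{ss:stabilize} again. We obtain
\[
\sum_{a'}C_{a'}\Big(\STO_{a'}(z^V_{\tau,r}*\tilde h)-\SO_{a'}(z^V_\tau*h)\Big)\SO_{a'}(h_w)\,\SO_{a'}(h_{w'})\prod_{v\notin N}\SO_{a'}(g_v)=0 .
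\]
The $a'$ that can contribute lie in a finite set that does not depend on $h_{w'}$. So we may choose the support of $h_{w'}$ small enough that only $a'=a$ remains. In that term, all the factors away from $o$ are nonzero. This proves (4) at $a$, and hence at $a_0$.
\end{proof}

\end{document}
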